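\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\Lim}{Lim}

\begin{document}

\title[Rigidity of periodic solutions]
{Rigidity of periodic solutions for the Lax reduction of the Benney chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the global space-periodic solutions of the dispersionless Lax reduction of the Benney chain, for any number of components and with no restriction on the type of the system. A solution that exists for all times is independent of time. The same is true for a solution that exists for all positive times and has hyperbolic initial data. Hence a Hamiltonian system with one and a half degrees of freedom and a periodic potential has a polynomial integral only if the force is a traveling wave. We also show that the analogous rigidity fails for geodesic flows: there is a real-analytic metric on the 2-torus with an irreducible cubic integral.
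\end{abstract}

\maketitle

\section{Motivation and results}

The Benney chain \cite{Ben} is the infinite system
$$A^k_t+A^{k+1}_x+kA^{k-1}A^0_x=0,\qquad k\ge0 .$$
To obtain its dispersionless Lax reduction, fix $n\ge2$, put $N=n+1$ and
$$F=\frac{p^{N}}{N}+u_1p^{n-1}+\dots+u_n ,$$
and define the moments by $(NF)^{1/N}=p+\sum A^kp^{-k-1}$. The chain then becomes the quasi-linear system
\begin{equation}\label{system}
(u_k)_t+(u_{k+1})_x-(n-k+1)\,u_{k-1}(u_1)_x=0,\qquad k=1,\dots,n,
\end{equation}
where $u_0=u_{n+1}=0$. We abbreviate it as $U_t+A(U)U_x=0$, with $U=(u_1,\dots,u_n)$.

The system has a mechanical meaning, which goes back to Kozlov \cite{K}. With $u=u_1$, it is equivalent to
\begin{equation}\label{cons}
F_t+pF_x-u_xF_p=0 .
\end{equation}
This says that $F$ is a first integral for the Hamiltonian $H=p^2/2+u(x,t)$. It has been conjectured, by analogy with Birkhoff's conjecture on billiards, that traveling waves are the only integrable periodic potentials (see \cite{B09}). For polynomial integrals this amounts to saying that doubly periodic solutions of \eqref{system} do not depend on $t$.

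The characteristic polynomial of $A(U)$ is $F_p$. So the system may change type, and its intermediate eigenvalues need not be genuinely non-linear. Bialy proved the conjecture for $n=2$ \cite{B94} and $n=3$ \cite{B09}. For $n=2$, periodicity in time was later removed \cite{B13,BM12}. For general $n$ the known results restrict the spectrum. Bialy treated the case of no real eigenvalues (see the remarks in \cite[Section 1]{BM}). The main theorem of Bialy and Mironov \cite{BM} treats the case of exactly one real eigenvalue, provided that $F_p$ can be factorized continuously. In the strictly hyperbolic regime the two extreme Riemann invariants are known to be constant \cite{B09}, and the classification is left open in \cite{BM}.

Our main result needs none of these restrictions.

\begin{theorem}\label{main}
Let $n\ge2$ and let $U$ be a real $C^2$ solution of \eqref{system} of period $1$ in $x$. Assume one of the following:
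\begin{itemize}
\item[(a)] $U$ is defined for all $t\in\R$;
\item[(b)] $U$ is defined for all $t\ge0$, and the eigenvalues of $A(U(x,0))$ are real for every $x$.
\end{itemize}
Then $U$ does not depend on $t$. Moreover, either $U$ is constant, or $n$ is odd and $F$ is a polynomial in $H=p^2/2+u_1(x)$ with constant coefficients.
\end{theorem}

\begin{remarks}
1. Neither periodicity nor boundedness in $t$ is assumed. Eigenvalues may collide and leave the real axis. Periodicity in $x$ is needed, as the solution $(u_1,u_2)=(-t,x)$ for $n=2$ shows.

2. By case (b), periodic hyperbolic initial data have no global $C^2$ solution unless they are stationary. This answers Question 2 at the end of \cite{B09}.

3. The smoothness $C^2$ is that of \cite{BM}. We do not treat $C^1$ solutions or non-polynomial integrals.
\end{remarks}

The polynomial case of the conjecture follows in all degrees.

\begin{corollary}\label{pot}
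Let $u\in C^2(\R^2)$ have period $1$ in $x$. Suppose that $H=p^2/2+u(x,t)$ has a first integral that is a polynomial in $p$ of positive degree, with $C^2$ coefficients of period $1$ in $x$. Then $u=V(x-\mu t)+h(t)$ for some constant $\mu$. If $u$ also has period $1$ in $t$ and $V$ is not constant, then $\mu$ is rational.
\end{corollary}

We also settle the $2\times2$ reduction proposed in \cite{BM} as a test case for the hyperbolic regime.

\begin{corollary}\label{two}
Every $C^2$ solution of
$$w_t+(wv)_x=0,\qquad v_t+\tfrac12(w^2-3v^2)_x=0$$
that is periodic in $x$ and defined for all $t\ge0$ is constant.
\end{corollary}

Our second result concerns the parallel problem for geodesic flows on the 2-torus. There the conjecture is that a metric with a non-trivial polynomial integral has one of degree at most two \cite{KD,BKF}; see also \cite{Sh}. Kozlov and Denisova \cite{KD} proved this when the conformal factor is a trigonometric polynomial. Bialy and Mironov showed that the problem is again governed by a semi-Hamiltonian system \cite{BM11a,BM14}, and studied its elliptic regions in degrees three and four \cite{BM11b}. One might expect an analogue of Theorem~\ref{main} to hold. It does not.

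\begin{theorem}\label{geo}
There is a real-analytic Riemannian metric on the 2-torus whose geodesic flow has a non-zero integral that is a homogeneous cubic polynomial in the momenta, but has no non-zero linear integral and no quadratic integral other than multiples of the energy.
\end{theorem}

In Sections \ref{s:crit} and \ref{s:liou} we show that $U$ is bounded and that its complex Riemann invariants are constant. In Section \ref{s:per} we study the periods of $p\,dx-H\,dt$ on the complex level sets of $F$. In Section \ref{s:proof} we show that the time period is an entire function of $p$, and therefore equals $H$. Theorem~\ref{geo} is proved in Section \ref{s:geo}, which is independent of the rest.

\section{Critical values and characteristics}\label{s:crit}

Until the end of Section \ref{s:proof}, $U$ is as in Theorem~\ref{main} and $y=(x,t)$. A \emph{critical point} is a pair $(\lambda,y)$ with $\lambda\in\C$ and $F_p(\lambda,y)=0$. It is \emph{real} if $\lambda\in\R$, and \emph{simple} if $\lambda$ is a simple root of $F_p$. Its \emph{value} is $r=F(\lambda,y)$; these values are the Riemann invariants. We write $r_x=F_x(\lambda,y)$, so that $F_t(\lambda,y)=-\lambda r_x$ by \eqref{cons}. The critical point is \emph{active} if $r_x\ne0$.

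Sums over $\lambda$ run over the roots of $F_p$ with multiplicities. Let $\Sigma_t\subset\C$ be the compact set of critical values at time $t$, and let $R(t)=\max_{c\in\Sigma_t}|c|$. We use the projection $\Pi(c)=\re c+\im c$.

Part (i) of the first lemma is a form of \cite[Theorem 2.1]{BM}.

\begin{lemma}\label{basic}
{\rm(i)} If critical points $(\lambda,y)$ tend to $(\lambda_0,y_0)$, then
$$r=r_0+(r_x)_0\big(x-x_0-\lambda_0(t-t_0)\big)+o(|y-y_0|).$$
Along a $C^1$ path $y(s)$ the critical points can be labeled continuously. Their values are then $C^1$, and $\dot r=r_x(\dot x-\lambda\dot t)$.

{\rm(ii)} $|u_k(x,t)|\le C R(t)^{(k+1)/N}$, where $C$ depends only on $n$.

{\rm(iii)} The values of all inactive real critical points, at all times, form a subset of $\Sigma_0\cap\R$ of Lebesgue measure zero.
\end{lemma}

\begin{proof}
(i) The difference $F(\lambda,y)-F(\lambda,y_0)$ gives the linear term. The remainder $F(\lambda,y_0)-F(\lambda_0,y_0)$ is $O(|\lambda-\lambda_0|\,|F_p(\lambda,y_0)|)$, and
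$$F_p(\lambda,y_0)=F_p(\lambda,y_0)-F_p(\lambda,y)=O(|y-y_0|).$$
The roots of a continuous family of monic polynomials over an interval can always be labeled continuously \cite[Chapter II, Theorem 5.2]{Kato}.

(ii) Suppose that all critical values of a polynomial of our form vanish. Then a root of $F_p$ of multiplicity $d$ is a root of $F$ of multiplicity $d+1$. Counting roots shows that there is only one, so $F=p^N/N$. The estimate follows by compactness and weighted homogeneity.

(iii) The flow of $H$ consists of $C^1$ diffeomorphisms of the $(p,x)$-cylinder and preserves $F$. So the critical values of the real function $(p,x)\mapsto F(p,x,t)$ do not depend on $t$. Apply Sard's theorem to this $C^2$ function at $t=0$.
\end{proof}

The simple real critical points form a surface, on which $\partial_t+\lambda\partial_x$ is a $C^1$ vector field. Its trajectories are the \emph{characteristics}, and $r$ is constant along them. Since $U$ is bounded on compact time intervals, a characteristic continues in either direction until it meets the end of the time interval or accumulates at a multiple real critical point with the same value.

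\begin{lemma}\label{cusp}
Let $(\lambda_0,y_0)$ be an active critical point with real value $c$, at an interior moment of time. Suppose that it is non-real or multiple. Then arbitrarily close to it there are critical points whose values satisfy $r\notin\R$ and $\Pi(r)=c$.
\end{lemma}

\begin{proof}
If $\lambda_0\notin\R$, the linear term in Lemma~\ref{basic}(i) is an isomorphism $D:\R^2\to\C$. On the segment $y=y_0+\eps D^{-1}(i+s)$, $|s|\le2$, a continuous branch of critical points near $\lambda_0$ has $r=c+\eps(i+s)+o(\eps)$. The intermediate value theorem gives the claim.

Let $\lambda_0$ be real, of multiplicity $d\ge2$, and put $b=(r_x)_0\ne0$. Differentiating \eqref{cons} in $p$ gives $F_{pt}+\lambda_0F_{px}=-b$ at our point. Substitute
$$p=\lambda_0+\eps Z,\qquad t=t_0+\eps^dS,\qquad x=x_0+\lambda_0\eps^dS+\eps^{d+1}X .$$
Since $U\in C^2$ and $2d>d+1$, Taylor's formula gives, locally uniformly,
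$$\eps^{-d-1}(F-c)\longrightarrow aZ^{d+1}-bSZ+bX,\qquad a\in\R\setminus\{0\}.$$
Choose $S=\pm1$ so that $(d+1)aZ^d=bS$ has a non-real root $Z_0$. This root is simple. So for small $\eps$ and bounded $X$ there is a critical point, continuous in $X$, with value
$$r=c+\eps^{d+1}b\Big(X-\frac{d}{d+1}SZ_0\Big)+o(\eps^{d+1}).$$
This value is not real, and $\Pi(r)=c$ for a suitable $X$.
\end{proof}

\section{A Liouville theorem for complex Riemann invariants}\label{s:liou}

In \cite{B09,BM} the complex Riemann invariants are handled by the maximum principle. We use instead an integral identity, which is not affected by collisions of eigenvalues. It says that the signed area enclosed by the complex critical values grows with time.

\begin{lemma}\label{area}
Let $f,g\in C^1(\R)$ with $g(0)=0$, and put
$$m_{f,g}(t)=-\int_0^1\sum_\lambda\sgn(\im\lambda)\,f(\Pi (r))\,g(\im r)\,\Pi(r_x)\,dx .$$
Then
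\begin{equation}\label{id}
m_{f,g}(t_2)-m_{f,g}(t_1)=\int_{t_1}^{t_2}\!\!\int_0^1\sum_\lambda f(\Pi (r))\,g'(\im r)\,|\im\lambda|\,|r_x|^2\,dx\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Regard $G=F-pF_p$ as a function of $(p,x,t)$ with $p\in\C$. Then
$$dG=\vartheta-p\,dF_p,\qquad \vartheta=F_x\,dx+F_t\,dt.$$
Let $\psi_\eps\ge0$ be a smooth function on $\C$ of integral one, supported in the $\eps$-disc. Let $\Omega_\eps$ be the pull-back by $F_p$ of $\psi_\eps$ times the area form. It is closed, and its wedge products with $dF_p$ and $d\overline{F_p}$ vanish. Hence the 3-form
$$\Theta=f(\Pi (G))\,g(\im G)\,d\Pi(G)\wedge\Omega_\eps=f\,g\;\Pi(\vartheta)\wedge\Omega_\eps$$
satisfies
$$d\Theta=f\,g'\,\im\vartheta\wedge\re\vartheta\wedge\Omega_\eps=f\,g'\,\im(F_x\overline{F_t})\,dx\wedge dt\wedge\Omega_\eps .$$
The form $\Theta$ vanishes for real $p$, and also for large $|p|$ when $t_1\le t\le t_2$. Stokes' formula on $\{\im p\ge0\}\times(\R/\Z)\times[t_1,t_2]$ gives
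$$-\Big[\int_0^1\!\!\int_{\im p>0}f\,g\,\Pi(F_x)\,d\mu_\eps\,dx\Big]_{t_1}^{t_2}
=\int_{t_1}^{t_2}\!\!\int_0^1\!\!\int_{\im p>0}f\,g'\,\im(F_x\overline{F_t})\,d\mu_\eps\,dx\,dt ,$$
where $\mu_\eps$ is the measure with density $\psi_\eps(F_p)|F_{pp}|^2$ in the $p$-plane.

Both integrands are continuous and vanish for real $p$. As $\eps\to0$, the measure $\mu_\eps$, which has mass $n$, tends weakly to $\sum_\lambda\delta_\lambda$. At a critical point we have $G=r$ and $\im(F_x\overline{F_t})=\im\lambda\,|r_x|^2$. Do the same in the lower half-plane and subtract.
\end{proof}

The size of the solution is controlled by the length of the non-real part of $\Sigma_t$,
$$\ell(t)=\int_0^1\sum_{\lambda:\ r\notin\R}|r_x|\,dx .$$

\begin{lemma}\label{size}
For every $T>0$ we have $R(T)\le2R(0)+2\ell(T)$.
\end{lemma}

\begin{proof}
Let $\xi\in\R$ with $|\xi|>2R(0)$, so that the line $L=\{\Pi=\xi\}$ misses $\Sigma_0$. Suppose that $L$ also misses $\Sigma_T\setminus\R$. We claim that no active critical point with $0<t<T$ has its value on $L$.

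First let $c\in L\setminus\R$, and put $\delta=|\im c|/2$. Take $g=0$ on $[-\delta,\delta]$ with $g'>0$ elsewhere. Take $f\ge0$ with $f(\xi)>0$, supported so close to $\xi$ that $f(\Pi(\cdot))g(\im\cdot)$ vanishes on the compact set $\Sigma_0\cup\Sigma_T$. Then $m_{f,g}(0)=m_{f,g}(T)=0$. The integrand in \eqref{id} is continuous and non-negative, so all critical points with $0\le t\le T$ and value near $c$ are inactive. If $c$ were a critical value at such a time, then by Lemma~\ref{basic}(i) it would remain one along the line $x=\mathrm{const}$ up to time $T$. This is excluded. So $L\setminus\R$ contains no critical value for $0\le t\le T$.

Now consider an active critical point with value $\xi$ and $0<t<T$. By Lemma~\ref{cusp} and the last paragraph, it is real and simple. Follow its characteristic backwards. Since $\xi\notin\Sigma_0$, the characteristic accumulates at a multiple real critical point at a positive time. This point is active by Lemma~\ref{basic}(iii), and Lemma~\ref{cusp} gives a contradiction. The claim is proved.

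The set $\Sigma_T$ is symmetric under conjugation, so it contains a value with $|\Pi|\ge R(T)$. Continue this value along $x=\mathrm{const}$ back to $t=0$. We get a $C^1$ function $\Pi(r(t))$ with $|\Pi(r(0))|\le2R(0)$. By Sard's theorem in one variable, the numbers $\xi$ with $|\xi|>2R(0)$ that it takes with non-zero derivative for $0<t<T$ have measure at least $R(T)-2R(0)$. By the claim they all belong to $\Pi(\Sigma_T\setminus\R)$. Finally, $\Sigma_T$ is the union of $n$ curves of class $C^1$ parametrized by $x\in[0,1]$, so $\Pi(\Sigma_T\setminus\R)$ has measure at most $\sqrt2\,\ell(T)$.
\end{proof}

\begin{theorem}\label{liou}
The solution $U$ is bounded. Every active critical point at an interior moment of time is real and simple.
\end{theorem}

\begin{proof}
Let $m=m_{1,g}$ with $g(s)=\sgn(s)|s|^{1/2}$. Apply \eqref{id} to the increasing functions $s(s^2+\eps^2)^{-1/4}$ and let $\eps\to0$. By Fatou's lemma,
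$$m(t_2)-m(t_1)\ge\frac12\int_{t_1}^{t_2}\!\!\int_0^1\sum_{r\notin\R}\frac{|\im\lambda|}{|\im r|^{1/2}}\,|r_x|^2\,dx\,dt .$$
In particular $m$ is non-decreasing. Below, $c_0$ and $C$ denote positive constants independent of $t$. Taylor's formula at $\lambda$ and Lemma~\ref{basic}(ii) give
$$2|\im r|=|F(\bar\lambda)-F(\lambda)|\le CR^{1-2/N}|\im\lambda|^2 .$$
Also $R\le C(1+\ell)$ for $t\ge0$, by Lemma~\ref{size}. With the Cauchy--Schwarz inequality we obtain, for non-negative times,
\begin{equation}\label{ode}
m(t_2)-m(t_1)\ge c_0\int_{t_1}^{t_2}(1+\ell)^{\frac1N-\frac12}\,\ell^2\,dt,\qquad |m|\le C(1+\ell)^{\frac12}\,\ell .
\end{equation}

Suppose that $m(t_1)>0$ for some $t_1$; we may take $t_1\ge0$. Then $\ell$ is bounded away from zero for $t\ge t_1$. So $m\le C\ell^{3/2}$ there, and
$$m(t)\ge m(t_1)+c_0\int_{t_1}^t m(s)^{1+\frac{2}{3N}}\,ds .$$
This forces $m$ to become infinite in finite time, which is impossible. Hence $m\le0$.

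In case (b) we have $m(0)=0$, so $m\equiv0$. In case (a), the symmetry $(x,t)\mapsto(-x,-t)$ of \eqref{system} replaces $m(t)$ by $-m(-t)$, so again $m\equiv0$. By \eqref{ode} and the same symmetry, $\ell=0$ for almost every $t$. By continuity, all critical points with non-real value are inactive, and $\ell\equiv0$.

Boundedness now follows from Lemmas~\ref{size} and \ref{basic}(ii). The second statement follows from Lemma~\ref{cusp}, because critical points close to an active one are active.
\end{proof}

\section{Periods of the complex level sets}\label{s:per}

Fix an interior moment of time and shift it to $t=0$. Put $Y=\R\times[0,\infty)$. Over $Y$ all non-real critical points are inactive, so by Lemma~\ref{basic}(i) their values are constant along continuous branches. This has two consequences.

First, the non-real critical values form a finite set $\Sigma$ that does not depend on $y$.

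Second, the value is a locally constant function on the set of non-real critical points, since nearby ones are joined by a branch over a segment. So these points have only countably many values. Call $c\in\R$ \emph{good} if every critical point over $Y$ with value $c$ is active, and hence real and simple. By Lemma~\ref{basic}(iii), almost every $c$ is good.

Let $c\notin\R\cup\Sigma$. The roots of $F=c$ are simple everywhere, so they are $N$ bounded $C^2$ functions $P(y)$ on $Y$. Locally they are holomorphic in $c$. For large $|c|$ we have, uniformly on $Y$,
\begin{equation}\label{asym}
P=\kappa-\frac u\kappa+O(\kappa^{-2}),\qquad \frac{P^2}{2}+u=\frac{\kappa^2}{2}+O(\kappa^{-1}),
\end{equation}
where $\kappa$ runs over the solutions of $\kappa^N=Nc$. Thus the shift $x\mapsto x+1$ permutes the functions $P$ trivially for large $|c|$. Each half-plane remains connected after $\Sigma$ is removed, so $P$ is periodic in $x$ for all $c\notin\R\cup\Sigma$.

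By \eqref{cons}, each root satisfies the generating conservation law of the Benney chain,
\begin{equation}\label{hj}
P_t+(P^2/2+u)_x=0 .
\end{equation}
Define its two periods by
$$I(P)=\int_0^1P\,dx,\qquad E(P)=\Lim_{T\to\infty}\frac1T\int_0^T\!\!\int_0^1\Big(\frac{P^2}2+u\Big)dx\,dt .$$
The first does not depend on $t$. In the second, $\Lim$ is the limit along a fixed non-principal ultrafilter on the positive integers; for doubly periodic solutions it is the ordinary limit. Both periods are locally holomorphic in $c$, by Montel's theorem.

Choose a strip $0<\im c<\delta$ free of points of $\Sigma$. In it the roots are single-valued functions $P_1(c,y),\dots,P_N(c,y)$, with periods $I_j(c)$ and $E_j(c)$. As $\tilde c$ moves along a segment from $c$ to $c'$, we have $\prod_k|P_j(\tilde c,y)-P_k(c,y)|=N|\tilde c-c|$. So $P_j(\tilde c,y)$ stays in a union of $N$ discs of radius $(N|c'-c|)^{1/N}$, and by connectedness
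$$|P_j(c',y)-P_j(c,y)|\le2N\,(N|c'-c|)^{1/N}.$$
Therefore $P_j$, $I_j$ and $E_j$ extend continuously to real $c$, uniformly in $y$. The extended $P_j$ list the roots of $F=c$ with multiplicities.

For a $C^1$ curve $x=X(t)$ and $0\le\im c<\delta$ we have
\begin{multline}\label{action}
\int_0^T\Big(P_j\dot X-\frac{P_j^2}2-u\Big)\Big|_{x=X(t)}dt\\
=I_j\cdot\big(X(T)-X(0)\big)-\int_0^T\!\!\int_0^1\Big(\frac{P_j^2}2+u\Big)dx\,dt+O(1),
\end{multline}
with an error of at most $4\sup_Y|P_j|$. Indeed, for $\im c>0$ equation \eqref{hj} gives a function $S$ with $dS=P_j\,dx-(P_j^2/2+u)\,dt$. The function $S-I_jx$ is periodic in $x$ and differs from its $x$-average by at most $2\sup|P_j|$. This average has $t$-derivative $-\int_0^1(P_j^2/2+u)\,dx$. The case of real $c$ follows by continuity.

The next lemma is the main step. It takes the place of genuine non-linearity.

\begin{lemma}\label{fold}
Let $c$ be good, and let $P_j(c,y_0)=P_k(c,y_0)$ for some $j\ne k$ and $y_0\in Y$. Then $E_j(c)=E_k(c)\in\R$.
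\end{lemma}

\begin{proof}
The common root is a simple real critical point with value $c$. As $c$ is good, its characteristic $x=X(t)$ exists for all $t\ge0$. Along it $\lambda$ is a root of $F=c$ of multiplicity exactly two, so by continuity $P_j=P_k=\lambda\in\R$ on the whole curve. Put $\omega=\Lim X(T)/T$, which is finite because $\lambda$ is bounded. Then \eqref{action} gives
\begin{equation}\label{rel}
\omega I_j(c)-E_j(c)=\omega I_k(c)-E_k(c)\in\R .
\end{equation}
It remains to prove that $\omega=0$.

Since $r_x\ne0$, every real $c'$ near $c$ is the value of a nearby critical point. By continuity, the two roots that meet there are again $P_j$ and $P_k$. If $c'\ne c$ is good, we get a second characteristic $X'(t)$, on which $P_j(c')=P_k(c')$.

The two curves do not meet on the cylinder. Suppose that they meet at $y$, and join $c$ to $c'$ by a simple arc $\Gamma$ through the strip. Then $P_j(\Gamma,y)\cup P_k(\Gamma,y)$ is a Jordan curve. The polynomial $F(\cdot,y)$ maps its interior onto a bounded open set whose boundary lies in $\Gamma$. This is impossible, because an arc does not separate the plane.

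Thus $X-X'$ never takes an integer value, and so it is bounded. Hence $X'$ has the same $\omega$ as $X$. The function
$$\omega\,(I_j-I_k)-(E_j-E_k)$$
therefore vanishes at all good points near $c$, and by continuity on a real interval. It is holomorphic in the strip, so it vanishes identically.

Now let $c$ tend to $+\infty$ in the strip, and put $\kappa=(Nc)^{1/N}$. By \eqref{asym}, there are distinct $N$-th roots of unity $\zeta_j$ and $\zeta_k$ such that
$$\omega(\zeta_j-\zeta_k)\,\kappa-\tfrac12(\zeta_j^2-\zeta_k^2)\,\kappa^2=O(\kappa^{-1}).$$
Both coefficients must vanish, so $\omega=0$.
\end{proof}

\begin{lemma}\label{conj}
Let $c$ be good, and let $P_k(c,y_0)=\overline{P_j(c,y_0)}$ for some $y_0\in Y$, where $j=k$ is allowed. Then $E_k(c)=\overline{E_j(c)}$.
\end{lemma}

\begin{proof}
The set $W=\{y\in Y:P_k=\overline{P_j}\}$ is closed and non-empty. If $W=Y$, the statement is clear. Otherwise $W$ has a boundary point $y_1$ relative to $Y$. The root $P_j(c,y_1)$ cannot be simple, for then $W$ would contain a neighborhood of $y_1$. Since $c$ is good, this root is real and double. So it equals $P_l(c,y_1)$ for exactly one $l\ne j$, and $k\in\{j,l\}$. By Lemma~\ref{fold}, $E_j(c)=E_l(c)\in\R$.
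\end{proof}

\section{Recovering the Hamiltonian from the periods}\label{s:proof}

\begin{theorem}\label{entire}
For every $c\notin\R\cup\Sigma$ and every root $P$ of $F=c$, we have $P^2/2+u\equiv E(P)$ on $Y$.
\end{theorem}

\begin{proof}
Fix $y_0\in Y$ and write $F(p)=F(p,y_0)$. For $p\in\C$ with $F(p)\notin\R\cup\Sigma$, let $P$ be the root of level $F(p)$ with $P(y_0)=p$, and put $\Phi(p)=E(P)$. The function $\Phi$ is holomorphic and bounded on bounded sets, and $\Phi(\bar p)=\overline{\Phi(p)}$.

Let $F(p_0)=c\in\R$ and $F_p(p_0)\ne0$, so that $F$ is a local coordinate at $p_0$. Define $j$ and $k$ by $P_j(c,y_0)=p_0$ and $P_k(c,y_0)=\bar p_0$. Near $p_0$ we have
$$\Phi=E_j(F)\ \text{ where }\im F>0,\qquad \Phi=\overline{E_k(\bar F)}\ \text{ where }\im F<0 .$$
For real $c'$ near $c$ we still have $P_k(c',y_0)=\overline{P_j(c',y_0)}$. By Lemma~\ref{conj} the two boundary values agree at good $c'$, and by continuity at all $c'$ near $c$. By Morera's theorem $\Phi$ extends holomorphically across $p_0$.

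Only finitely many points remain, and they are removable singularities. So $\Phi$ is entire. By \eqref{asym},
$$\Phi(p)=\frac{\kappa^2}2+O(\kappa^{-1})=\frac{p^2}2+u(y_0)+O(p^{-1}).$$
Liouville's theorem gives $\Phi(p)=p^2/2+u(y_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Theorem~\ref{entire} and \eqref{hj} give $P_t=0$ for all roots of $F=c$. Hence $F_t=0$ on $Y$. The initial moment of $Y$ was an arbitrary interior moment, so $U$ does not depend on $t$.

If $u$ is constant, \eqref{cons} gives $F_x=0$. Otherwise write $F=Q_0(H,x)+p\,Q_1(H,x)$, with $Q_0$ and $Q_1$ polynomial in the first variable $h$. The odd and even parts of \eqref{cons} in $p$ read
$$\partial_xQ_0=0,\qquad 2(h-u)\,\partial_xQ_1-u_xQ_1=0 .$$
So the polynomial $(h-u(x))\,Q_1(h,x)^2$ does not depend on $x$. It has the infinitely many roots $u(x)$, hence $Q_1=0$. Thus $F=Q_0(H)$, and $N$ is even.
\end{proof}

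\begin{proof}[Proof of Corollary~\ref{pot}]
We use the normalization of \cite{B09,BM}. Replacing the integral by its cube, we may assume that it is $a_0p^N+a_1p^{N-1}+a_2p^{N-2}+\dotsb$ with $N\ge3$ and $a_0\not\equiv0$. The top three coefficients in \eqref{cons} give
$$(a_0)_x=0,\qquad (a_0)_t+(a_1)_x=0,\qquad (a_1)_t+(a_2)_x=Na_0u_x .$$
By periodicity in $x$, the coefficients $a_0$ and $a_1$ are constant. Normalize $a_0=1/N$ and put $\mu=-a_1$. Then $a_2-u$ depends only on $t$. In the variables $p-\mu$ and $x-\mu t$ the integral has the form $F$ and gives a solution of \eqref{system}, periodic in $x$, for which $u_1-u$ depends only on $t$. Apply Theorem~\ref{main}(a). If $u$ has period $1$ in $t$, then $V'$ has the periods $1$ and $\mu$, which gives the last statement.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{two}]
Rescale $x$ and $t$ by the same factor so that the period is $1$. Put $f=v+\sqrt5\,w$ and $g=v-\sqrt5\,w$. By \cite[Section 6]{BM}, the polynomial
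$$F=\tfrac15(p-f)^2(p-g)^2(p+2f+2g)$$
satisfies \eqref{cons} with $n=4$. Its roots are real, hence so are those of $F_p$. By Theorem~\ref{main}(b) its coefficients are constant, and therefore so are $f$ and $g$.
\end{proof}

\section{A hyperbolic 3 by 3 system for geodesic flows}\label{s:geo}

Here we prove Theorem~\ref{geo}. We use Tsarev's generalized hodograph method \cite{T}, which was applied to the local problem by Pavlov and Tsarev \cite{PT}. The new point is that hexagonal symmetry reduces the periodicity conditions to a single linear equation, which can be solved. (Reflection symmetry is also the source of the periodic solutions of gas dynamics found by Temple and Young \cite{TY}.)

Consider a metric $e^{2\sigma(q)}|dq|^2$, $q\in\R^2$. Put $\e(\theta)=(\cos\theta,\sin\theta)$ and $\nu(\theta)=(-\sin\theta,\cos\theta)$. Unit covectors are $(p_1,p_2)=e^\sigma\e(\theta)$, and up to a positive factor the geodesic vector field is
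$$\mathcal X=\langle\e,\nabla\rangle+\langle\nu,\nabla\sigma\rangle\,\partial_\theta .$$
We look for an integral
$$F=e^{3\sigma}\cos3\theta+a\cos\theta+b\sin\theta .$$
This is the restriction of the cubic $\re(p_1+ip_2)^3+e^{-3\sigma}(p_1^2+p_2^2)(ap_1+bp_2)$.

For $(\sigma,a,b)$ near $0$, the function $F$ has non-degenerate maxima $\theta_j$ near $2\pi j/3$, $j=1,2,3$. The values $r_j=F(\theta_j)$ satisfy $dr_j=3\,d\sigma+\cos\theta_j\,da+\sin\theta_j\,db$ at the origin. So $r=(r_1,r_2,r_3)$ is a system of analytic coordinates near $\mathbf1=(1,1,1)$ on the space of triples $(\sigma,a,b)$. We have
$$\mathcal X(e^{3\sigma}\cos3\theta)=3e^{3\sigma}(\sigma_{q_1}\cos2\theta-\sigma_{q_2}\sin2\theta).$$
Hence $\mathcal XF$ is a combination of $1$, $\cos2\theta$ and $\sin2\theta$, and it vanishes as soon as it vanishes at the three angles $\theta_j$. Thus $F$ is an integral if and only if
\begin{equation}\label{riem}
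\langle\e(\theta_j),\nabla r_j\rangle=0,\qquad j=1,2,3 .
\end{equation}

Write $\partial_j=\partial/\partial r_j$, $s_j=\partial_j\sigma$ and $\theta_{ij}=\theta_i-\theta_j$. At $r=\mathbf 1$ we have $s_j=1/9$. Put
$$\n_i=e^\sigma\sqrt{s_i}\;\nu(\theta_i),\qquad \beta_{ij}=-\sqrt{s_is_j}\,\frac{\cos\theta_{ij}}{\sin^2\theta_{ij}} .$$
The following computation is of the Gibbons--Tsarev type \cite{GT}; compare \cite{BM14}.

\begin{lemma}\label{lame}
For distinct $i,j,k$ we have $\partial_j\n_i=\beta_{ij}\n_j$ and $\partial_k\beta_{ij}=\beta_{ik}\beta_{kj}$.
\end{lemma}

\begin{proof}
The function $\cot(\theta-\theta_j)F_\theta$ is a trigonometric polynomial with only first and third harmonics. Its third harmonic is $-3e^{3\sigma}\cos3\theta$. So $\partial_jF+s_j\cot(\theta-\theta_j)F_\theta$ is a first harmonic. It vanishes at both $\theta_i$ with $i\ne j$, hence
$$\partial_jF=-s_j\cot(\theta-\theta_j)\,F_\theta .$$
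Evaluating at $\theta_j$ gives $s_j=-1/F_{\theta\theta}(\theta_j)$. Differentiating once and twice in $\theta$ at $\theta_i$ gives
$$\partial_j\theta_i=s_j\cot\theta_{ij},\qquad \partial_js_i=-\frac{2s_is_j}{\sin^2\theta_{ij}} .$$
The first formula of the lemma follows, because $\nu(\theta_j)=\cos\theta_{ij}\,\nu(\theta_i)+\sin\theta_{ij}\,\e(\theta_i)$. For the second, compare the coefficients of the independent vectors $\n_j$ and $\n_k$ in $\partial_k\partial_j\n_i=\partial_j\partial_k\n_i$.
\end{proof}

The substitutions $\theta\mapsto\theta-2\pi/3$ and $\theta\mapsto-\theta$ preserve our family of functions $F$, and they generate all permutations of the $r_j$. The linear system
\begin{equation}\label{lin}
\partial_jw_i=\beta_{ij}w_j,\qquad i\ne j,
\end{equation}
is invariant under these permutations. The cyclic permutation of the indices rotates the vectors $\n_i$ by $2\pi/3$. For a horizontal vector $\gamma$, the reflection gives
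\begin{equation}\label{refl}
\langle\n_2(r_2,r_1,r_3),\gamma\rangle=-\langle\n_1(r),\gamma\rangle,\qquad \langle\n_3(1,1,r_3),\gamma\rangle=0 .
\end{equation}

We need Darboux's existence theorem \cite{D} in the following form. Let $D_1,D_2,D_3\subset\C$ be bounded convex domains containing $0$. Let $\rho_j$ be holomorphic on $D_j$ and bounded together with $\rho_j'$. The substitution $r_j=1+\eps\rho_j(z_j)$ turns \eqref{lin} into
\begin{equation}\label{pull}
\frac{\partial w_i}{\partial z_j}=B_{ij}w_j,\qquad B_{ij}=\eps\rho_j'\beta_{ij} .
\end{equation}
The \emph{data} of a solution are the restrictions of the $w_i$ to the corresponding $z_i$-axes.

\begin{lemma}\label{darb}
A holomorphic germ of a solution of \eqref{pull} at $0$ is determined by its data. For small $\eps$, any bounded holomorphic functions $h_i$ on $D_i$ are the data of a holomorphic solution on $D_1\times D_2\times D_3$, and
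$$\sup|w_i-h_i(z_i)|\le C\eps\max_j\sup|h_j| .$$
\end{lemma}

\begin{proof}
Suppose that the data vanish, and consider the Taylor terms of $w$ of lowest degree. Those of $w_i$ depend only on $z_i$, and so they vanish. This proves uniqueness.

For existence, let $z^{i,s}$ be the point $z$ with all coordinates except $z_i$ multiplied by $s$. Since $B_{ij}=O(\eps)$, the equations
$$w_i(z)=h_i(z_i)+\int_0^1\sum_{j\ne i}z_j\,(B_{ij}w_j)(z^{i,s})\,ds$$
are solved by a Neumann series, with the stated bound. Put $M_{ij}=\partial_{z_j}w_i-B_{ij}w_j$. For distinct $i,j,k$, the integral equations and Lemma~\ref{lame} give
$$z_jM_{ij}+z_kM_{ik}=0,\qquad \partial_{z_k}M_{ij}-\partial_{z_j}M_{ik}=B_{ik}M_{kj}-B_{ij}M_{jk}.$$
So the Taylor terms of $M$ of lowest degree define, for each $i$, a polynomial 1-form in $(z_j,z_k)$ that is closed and annihilates the Euler vector field. Such a form is zero. Hence $M=0$.
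\end{proof}

Put $\chi(\phi)=\cos\phi-1$ and
$$\Omega=\{|\re\phi|<20,\ |\im\phi|<1\},\qquad \Delta=\{|z|<3\},$$
so that $\chi(\Omega)\subset\Delta$. For $\phi\in\Omega^3$ define $r(\phi)$ by $r_j=1+\eps\chi(\phi_j)$.

Let $\n_j^0=\n_j(\mathbf1)=\frac13\nu(2\pi j/3)$. Let $\gamma=(-4\sqrt3\,\pi,0)$, and let $\gamma'$ be $\gamma$ rotated by $2\pi/3$. Writing $\langle\n,q\rangle$ for the triple $(\langle\n_j,q\rangle)_j$, we have
$$\langle\n^0,\gamma\rangle=\tau:=2\pi(1,-1,0),\qquad \langle\n^0,\gamma'\rangle=\tau':=2\pi(0,1,-1).$$

\begin{lemma}\label{quasi}
For small $\eps>0$, the system \eqref{pull} with $r=r(\phi)$ has a holomorphic solution $w=\phi+O(\eps)$ on $\Omega^3$, real for real $\phi$, such that
$$w(\phi+\tau)-w(\phi)=\langle\n(r(\phi)),\gamma\rangle,\qquad w(\phi+\tau')-w(\phi)=\langle\n(r(\phi)),\gamma'\rangle$$
wherever the left-hand sides are defined.
\end{lemma}

\begin{proof}
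Let $g$ be a bounded holomorphic function on $\Delta$. Apply Lemma~\ref{darb} on $\Omega\times\Delta\times\Delta$, with $r=\mathbf1+\eps(\chi(\phi_1),z_2,z_3)$ and data $(\phi_1g(\chi(\phi_1)),0,0)$. Call the solution $v(\phi_1,z_2,z_3)$. By uniqueness, $v$ is odd in $\phi_1$ and is invariant under the exchange of the indices $2$ and $3$. Define
$$(Kg)(z)=v_2(2\pi,z,0)=v_3(2\pi,0,z).$$
The operator $K$ is linear and has norm $O(\eps)$ on bounded holomorphic functions on $\Delta$. Therefore the equation
\begin{equation}\label{fred}
2\pi g(z)-(Kg)(z)=\langle\n_1(1+\eps z,1,1),\gamma\rangle
\end{equation}
has a solution $g=1+O(\eps)$, real on the real axis. Fix this $g$.

Put $w^{(1)}(\phi)=v(\phi_1,\chi(\phi_2),\chi(\phi_3))$. Define $w^{(2)}$ and $w^{(3)}$ by cyclic permutation of the indices, and let $w=w^{(1)}+w^{(2)}+w^{(3)}$. Then $w$ is a solution and $w=\phi+O(\eps)$. Each $w^{(j)}$ is odd in $\phi_j$ and $2\pi$-periodic in the other two variables. Moreover, if $i\ne j$, $\phi_j=\pm2\pi$ and the third coordinate lies in $2\pi\Z$, then $w^{(j)}_i=\pm(Kg)(\chi(\phi_i))$.

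Since $r(\phi+\tau)=r(\phi)$, the difference $w(\phi+\tau)-w(\phi)$ is again a solution. With $g$ and $Kg$ evaluated at $\chi(s)$, its data are
\begin{align*}
w_1(s+2\pi,-2\pi,0)-w_1(s,0,0)&=2\pi g-Kg,\\
w_2(2\pi,s-2\pi,0)-w_2(0,s,0)&=-2\pi g+Kg,\\
w_3(2\pi,-2\pi,s)-w_3(0,0,s)&=Kg-Kg=0 .
\end{align*}
By Lemma~\ref{lame}, $\langle\n(r(\phi)),\gamma\rangle$ is also a solution. By \eqref{fred} and \eqref{refl} it has the same data. Uniqueness and analytic continuation give the first identity, and cyclic symmetry gives the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{geo}]
For $|q|<30$ and real $\phi$ with $|\phi_i|\le19$, consider the hodograph equations
$$W_i(\phi,q):=w_i(\phi)-\langle\n_i(r(\phi)),q\rangle=0,\qquad i=1,2,3 .$$
By Cauchy's estimates, $W=\phi-\langle\n^0,q\rangle+O(\eps)$ in $C^1$. So for small $\eps$ the contraction principle gives a unique solution
$$\phi(q)=\langle\n^0,q\rangle+O(\eps),$$
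and it is real-analytic by the implicit function theorem.

For $j\ne i$ we have $\partial W_i/\partial\phi_j=B_{ij}W_j$, which vanishes on the solution. Differentiating $W_i=0$ in $q$ therefore gives
$$\frac{\partial W_i}{\partial\phi_i}\,\nabla\phi_i=\n_i,\qquad \frac{\partial W_i}{\partial\phi_i}=1+O(\eps).$$
Since $\n_i\perp\e(\theta_i)$, the functions $r_i=1+\eps\chi(\phi_i(q))$ satisfy \eqref{riem}.

By Lemma~\ref{quasi}, $W(\phi+\tau,q+\gamma)=W(\phi,q)$. So uniqueness gives $\phi(q+\gamma)=\phi(q)+\tau$, and likewise $\phi(q+\gamma')=\phi(q)+\tau'$. The disc $|q|<30$ contains the closed parallelogram spanned by $\gamma$ and $\gamma'$. Hence $r$, and with it $(\sigma,a,b)$, defines real-analytic functions on the torus $\R^2/(\Z\gamma+\Z\gamma')$. This gives a metric with a cubic integral. Its conformal factor is
$$\Lambda=e^{2\sigma}=1+\frac{2\eps}9\sum_{j=1}^3\big(\cos\langle\n_j^0,q\rangle-1\big)+O(\eps^2).$$
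For small $\eps$, the Fourier coefficients of $\Lambda$ at the three pairwise non-parallel frequencies $\n^0_j$ are non-zero.

It remains to exclude lower degrees, by the classical argument \cite{Kol}. A quadratic integral has the form $\re(\alpha\Lambda e^{2i\theta})+B$ on unit covectors, with functions $\alpha(q)\in\C$ and $B(q)\in\R$. The third harmonic of the conservation equation says that $\alpha$ is anti-holomorphic, hence constant. After a rotation of the coordinates, $\alpha$ is real. The first harmonic then gives $B_{q_1}=-\alpha\Lambda_{q_1}$ and $B_{q_2}=\alpha\Lambda_{q_2}$, so $\alpha\Lambda_{q_1q_2}=0$.

If $\alpha\ne0$, the spectrum of $\Lambda$ lies on two lines, which is false for our metric. So $\alpha=0$ and $B$ is constant, that is, the integral is a multiple of the energy. The square of a non-zero linear integral is not such a multiple, so there is no non-zero linear integral either.
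\end{proof}

\end{document}
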